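\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,esint}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{assumption}[equation]{Assumption}
\theoremstyle{remark}
\newtheorem{example}[equation]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Mod}{Mod}
\newcommand{\dAR}{\dim_{\rm AR}}
\newcommand{\cE}{\mathcal E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cM}{\mathcal M}
\newcommand{\cG}{\mathcal G}
\newcommand{\bM}{\mathbb M}
\newcommand{\Z}{\mathbb Z}
\newcommand{\en}[1]{\Gamma\langle #1\rangle}

\title[Failure of the Loewner property for carpets]{Failure of the Loewner property for the Sierpi\'nski carpet and other symmetric self-similar metric spaces}
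\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Anttila and Eriksson-Bique established the combinatorial Loewner property for a large class of symmetric self-similar spaces. We study whether it can be upgraded to the Loewner property by a quasisymmetric change of metric. We prove that this is impossible for the standard Sierpi\'nski carpet, for every planar generalized Sierpi\'nski carpet, for the pentagonal carpet and for an infinite family of Menger curves. In particular, none of these spaces attains its Ahlfors regular conformal dimension. For the standard Menger sponge we exclude all Ahlfors regular metrics that support a $2$-Poincar\'e inequality. The main new tool is a Hopf-type boundary argument along a set of local reflection symmetry.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Overview}
Anttila and Eriksson-Bique \cite{AE} proved that limits of sufficiently symmetric iterated graph systems satisfy super-multiplicativity inequalities for discrete moduli. They deduced that these spaces have the \emph{combinatorial Loewner property} (CLP) of Bourdon--Kleiner \cite{BourK}. The strongest form one could hope to give this theorem is that the spaces become Loewner spaces, in the sense of Heinonen--Koskela \cite{HK}, after a quasisymmetric change of metric.

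Kleiner \cite[Conjecture 7.5]{Kl} conjectured that this is so for every approximately self-similar space with the CLP. Counterexamples are known among Laakso-type Menger curves \cite{AE2} and Cartesian products of fractals \cite{AE3}. For the Sierpi\'nski carpet the question is equivalent to the attainment problem of Bonk--Kleiner \cite[Problem 6.2]{BK}, and it has remained open; see the introduction of \cite{AE3}.

Much of the recent analysis on carpets is motivated by this problem. Kwapisz \cite{Kw} proposed a conjectural uniformization. Murugan--Shimizu \cite{MS} constructed self-similar $p$-energies, and showed that an attaining measure would be comparable to an energy measure. Yang \cite{Ya} proved that these energies are unique up to a constant factor. Murugan \cite{Mu} strengthened the estimates of \cite{AE} to discrete Poincar\'e inequalities on all generalized Sierpi\'nski carpets, and extended the results of \cite{MS} to that class.

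The present work answers the question in the negative, for the carpet and for several other examples covered by \cite{AE}.

\subsection{Basic framework}
We consider three kinds of spaces.

\begin{example}[\textbf{Planar carpets}]\label{ex:carpet}
Divide $[0,1]^2$ into $L^2$ equal squares, $L\geq3$, keep a proper subfamily, and iterate. The limit is a \emph{planar generalized Sierpi\'nski carpet} \cite{BB,BBKT} if the subfamily has all symmetries of the square, has connected union, contains all squares along the boundary, and satisfies the non-diagonality condition. The last condition says that two squares meeting only at a corner have a common side-neighbor in the family. The standard carpet is the case $L=3$.
\end{example}

\begin{example}[\textbf{Pentagonal carpet}]\label{ex:pent}
Join the midpoints of the sides of a pentagon by five \emph{spokes} to the vertices of a smaller central pentagon, and discard the central pentagon. Iterating gives a complex $\mathcal P_n$ of $5^n$ pentagons. Let $G_n$ be its side-adjacency graph. The \emph{pentagonal carpet} of \cite{AE} is the limit of the spaces $(G_n,2^{-n}d_{G_n})$.
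\end{example}

\begin{example}[\textbf{Menger curves}]\label{ex:menger}
Divide $[0,1]^3$ into $L^3$ equal cubes, $L\geq 3$, keep those that meet an edge of $[0,1]^3$, and iterate. We call the limit $\bM_L$. The standard Menger sponge is $\bM_3$.
\end{example}

\subsection{Main results}
Let $\dAR X$ be the Ahlfors regular conformal dimension of $X$. Let $\cM_{p,n}$ be the level $n$ discrete $p$-modulus of the curves whose diameter exceeds a small fixed constant. Definitions are recalled in Section \ref{sec:prelim}. Our starting point is the following case of \cite[Theorems 8.1 and 8.3]{AE}. For the standard carpet, and for the CLP of $\bM_3$, it goes back to \cite{BourK}.

\begin{theorem}[Anttila--Eriksson-Bique]\label{thm:AE}
Let $X$ be one of the spaces in Examples \ref{ex:carpet}--\ref{ex:menger}. Then $\cM_{p,n+m}\asymp\cM_{p,n}\cM_{p,m}$ for each $p\geq1$. The number $Q=\dAR X$ satisfies $Q>1$ and $\cM_{Q,n}\asymp1$, and $X$ has the combinatorial $Q$-Loewner property.
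\end{theorem}

Our main result is that these discrete estimates have no continuous counterpart in any Ahlfors regular metric of the conformal gauge.

\begin{theorem}\label{thm:main}
Let $X$ be a planar generalized Sierpi\'nski carpet, the pentagonal carpet, or $\bM_L$ with $L\geq6$.
\begin{enumerate}
\item $X$ is not quasisymmetric to a Loewner space.
\item The Ahlfors regular conformal dimension of $X$ is not attained.
\item For every $Q>1$ and every $Q$-Ahlfors regular metric in the conformal gauge of $X$, the family of all non-constant curves has zero $Q$-modulus.
\end{enumerate}
\end{theorem}

For the standard sponge we obtain a weaker statement, which does not settle the attainment problem.

\begin{theorem}\label{thm:sponge}
No Ahlfors regular metric in the conformal gauge of $\bM_3$ supports a $2$-Poincar\'e inequality.
\end{theorem}

Both results follow from a general criterion, Theorem \ref{thm:mirror}.

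\subsection{Main techniques}
We sketch the argument for the carpet. Suppose that it carries a $Q$-Loewner metric, so that $Q<2$. We first modify the $Q$-energy to make it exactly invariant under all similarities between cells, using the method of Sullivan and Tukia for uniformly quasiconformal groups \cite{Tu}. A blow-up then gives a new Loewner metric on the carpet and a harmonic function $f$ with $|\nabla f|=1$. This is a version of Cheeger's generalized linear functions \cite{Ch}. Blow-ups along cells were applied to attainment problems in \cite{KM,AE3}. The level sets of $f$, and those of its blow-ups, have dimension at most $Q-1<1$.

Next we take a rectangle whose corners lie in holes. The maximum of $f$ over the rectangle is attained on a side, and this side is a local mirror. By unfolding the potential of one cell, in the spirit of \cite{BB,BourK}, we get a single barrier that controls $f$ on both sides of the mirror. An argument modeled on Hopf's boundary lemma now shows that some blow-up of $f$ is constant on a whole segment, which is a contradiction.

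This last step needs a strong comparison principle, which is problematic for nonlinear energies. We obtain one because $|\nabla f|=1$ makes the equation for the difference of $f$ and the barrier non-degenerate, so that Moser's logarithmic estimate applies.

\subsection*{Organization}
Section \ref{sec:prelim} lists the results that we quote. Section \ref{sec:cells} states the general criterion and checks its assumptions for the examples. The invariant energy is built in Section \ref{sec:energy} and the function $f$ in Section \ref{sec:linear}. Section \ref{sec:proof} contains the boundary argument and the proofs of the main theorems. Section \ref{sec:further} records what remains open.

\section{Preliminaries}\label{sec:prelim}

\subsection{Conformal dimension}
All spaces are compact, connected and have more than one point. Continua are always non-degenerate. The letters $c,C$ denote positive constants that may change from line to line.

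Metrics $d$ and $\theta$ on $X$ are \emph{$\eta$-quasisymmetric} if
\[
\frac{\theta(x,y)}{\theta(x,z)}\leq\eta\left(\frac{d(x,y)}{d(x,z)}\right)\qquad\text{whenever }x\neq z,
\]
where $\eta$ is a homeomorphism of $[0,\infty)$. The \emph{conformal gauge} of $(X,d)$ consists of all metrics quasisymmetric to $d$. A metric is \emph{$Q$-Ahlfors regular}, or $Q$-regular for short, if it carries a measure $\mu$ with $\mu(B(x,r))\asymp r^Q$ for $0<r\leq\diam X$. The infimum of such $Q$ over the gauge is $\dAR X$.

We use the following standard facts.
\begin{itemize}
\item Metrics of diameter $1$ that are $\eta$-quasisymmetric to $d$ are equicontinuous with respect to $d$. Every sequence of them has a subsequence converging uniformly to a metric in the gauge \cite[Chapter 10]{He}.
\item For a continuum, $\dAR$ is at most the Assouad dimension of any metric in the gauge \cite[Theorem 14.16]{He}.
\item If a $Q$-regular space, $Q>1$, has a curve family of positive $Q$-modulus, then $Q$ is its conformal dimension \cite[Theorem 15.10]{He}.
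\end{itemize}

\subsection{Loewner spaces}
A metric measure space supports a \emph{$p$-Poincar\'e inequality} if
\[
\fint_B|u-u_B|\,d\mu\leq Cr\Big(\fint_{\lambda B}g^p\,d\mu\Big)^{1/p}
\]
for all balls $B$ of radius $r$, all continuous $u$, and all upper gradients $g$ of $u$. A \emph{$Q$-Loewner space}, $Q>1$, is a $Q$-regular space with a $Q$-Poincar\'e inequality. It has curve families of positive $Q$-modulus \cite{HK}, so $Q$ is its conformal dimension.

Let $(Y,\theta,\mu)$ be $Q$-Loewner. Let $W=N^{1,Q}(Y)$ be the Newtonian Sobolev space and $g_u$ the minimal weak upper gradient of $u$; see \cite{HKSTbook}. For open $V$, let $W_0(V)$ be the closure in $W$ of the functions with compact support in $V$. All the following statements are quantitative.

\begin{enumerate}[label=\textup{(L\arabic*)},leftmargin=*]
\item\label{L1} \cite{Ch,HKSTbook} The metric $\theta$ is biLipschitz to a geodesic metric, $W$ is reflexive, and $u\in W$ has a Lipschitz representative if $g_u\in L^\infty$. There is a measurable bundle of normed spaces $(T_y^*,|\cdot|_\theta)$ of bounded dimension, and a linear differential $\nabla$ on $W$ with $|\nabla u|_\theta=g_u$. It obeys the chain and Leibniz rules, and $\nabla u=0$ a.e.\ on each level set of $u$. Up to a null set, $Y$ is a countable union of charts, on each of which the differentials of finitely many Lipschitz functions form a basis of the fibers.

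\item\label{L2} \cite{KZ} $Y$ supports a $q$-Poincar\'e inequality for some $q<Q$.

\item\label{L3} \cite{Ty}, \cite[Sections 8--9]{HKST} Let $\phi$ be a quasisymmetry from $Y$ onto a $Q$-regular space $(Y',\mu')$. Then $Y'$ is $Q$-Loewner, and $\phi$ and $\phi^{-1}$ preserve null sets. The map $u\mapsto u\circ\phi$ is a bijection of the Sobolev spaces, and $\int_Ag_{u\circ\phi}^Q\,d\mu\asymp\int_{\phi(A)}g_u^Q\,d\mu'$ for all Borel sets $A$.

\item\label{L4} \cite[Theorem 5.9]{HK} Suppose that $Y$ supports a $p$-Poincar\'e inequality with $Q-1<p\leq Q$. There is $\Lambda\geq1$ such that
\begin{equation}\label{eq:cap}
\int_{B(x,\Lambda r)}g_u^p\,d\mu\geq c(\varepsilon)\,r^{Q-p}\big(\min_Eu-\max_{E'}u\big)_+^p
\end{equation}
for all continuous $u\in W$ and all continua $E,E'\subseteq B(x,r)$ of diameter at least $\varepsilon r$.

\item\label{L5} \cite{KS,Bj} Call $u\in W$ a \emph{quasiminimizer} in an open set $V$ if $\int_{\{\psi\neq0\}}g_u^Q\leq C\int_{\{\psi\neq0\}}g_{u+\psi}^Q$ for all $\psi\in W_0(V)$. Bounded quasiminimizers obey local H\"older estimates. If $u\geq0$ in $B(x,\Lambda r)\subseteq V$, where $\Lambda$ is a large constant, then $\sup_{B(x,r)}u\leq C\inf_{B(x,r)}u$. If $Y\setminus V$ is a finite union of continua and $u\in u_0+W_0(V)$ with $u_0$ Lipschitz, then $u$ takes its boundary values continuously.
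\end{enumerate}

\subsection{Discrete modulus}
Let $X$ be one of our examples. For a family of curves, $\Mod_p(\,\cdot\,,n)$ is the infimum of $\sum_K\varrho(K)^p$ over all \emph{admissible} weights $\varrho\geq0$ on the level $n$ cells $K$. Admissible means that the cells meeting any curve of the family have total weight at least $1$. This modulus is non-increasing in $p$.

We refer to \cite{AE} for the definition of the CLP, and use only two consequences of it. First, if $Q=\dAR X$, the discrete $Q$-modulus of the curves joining two fixed disjoint continua stays bounded below as $n\to\infty$. Second, every $Q$-regular metric in the gauge is $Q$-Loewner \cite[Section 1.6]{CEB}.

\section{Cell structures and mirrors}\label{sec:cells}

\subsection{Assumptions}
Let $(X,d)$ be a locally connected continuum. Suppose we are given maps $F_1,\dots,F_N:X\to X$ that multiply all distances by $1/L<1$, a finite group $\cG$ of isometries of $X$, and a closed $\cG$-invariant set $\partial X$. Put $X^\circ=X\setminus\partial X$. For a word $w=w_1\dots w_n$, possibly empty, write
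\[
F_w=F_{w_1}\circ\dots\circ F_{w_n},\qquad X_w=F_w(X),\qquad X_w^\circ=F_w(X^\circ).
\]
We call $X_w$ a \emph{cell} of level $n$, and $F_w(\partial X)$ its \emph{boundary}. The maps $F_w\circ g$ with $g\in\cG$ are the \emph{cell maps} of level $n$. The topological boundary of a set $A$ is denoted $\operatorname{bd}A$.

\begin{assumption}\label{ass:A}
The following hold.
\begin{enumerate}[label=\textup{(A\arabic*)},leftmargin=*]
\item $X=\bigcup_iX_i$, and $X_i^\circ\subseteq X^\circ\setminus X_j$ for all $j\neq i$.
\item\label{A2} A composition of cell maps is a cell map.
\item\label{A3} Each $X_w^\circ$ contains a ball of radius $cL^{-|w|}$.
\end{enumerate}
\end{assumption}

It follows that $X_w^\circ$ is open, dense in $X_w$, and disjoint from the other cells of the same level.

The second assumption describes a region $R$ bounded by a mirror $H$, together with a collar $U$ of $H$ that folds onto a single cell.

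\begin{assumption}\label{ass:B}
There are disjoint continua $H_0,H_1\subseteq\partial X$ with $X\setminus H_0$ connected. There are non-empty sets $R,U\subseteq X^\circ$ that are unions of cells of some level $n_0$. There is a continuous map $\Pi:U\to X$ whose restriction to each level $n_0$ cell in $U$ is the inverse of a cell map. The sets $H=\Pi^{-1}(H_0)$ and $U'=U\setminus\Pi^{-1}(H_1)$ satisfy the following.
\begin{enumerate}[label=\textup{(B\arabic*)},leftmargin=*]
\item\label{B1} $U'$ is open and $\operatorname{bd}R\subseteq H$.
\item\label{B2} Every point of $H$ lies in a level $n_0$ cell contained in $R\cap U$.
\item\label{B3} Every cell $K\subseteq R\cap U$ of level $m\geq n_0$ either satisfies $d(K,H)\geq cL^{-m}$, or is the image of a cell map $\phi$ with $\phi^{-1}(H)=H_0$.
\end{enumerate}
\end{assumption}

\begin{theorem}\label{thm:mirror}
Let $X$ satisfy Assumptions \ref{ass:A} and \ref{ass:B}, and let $1<Q<3$. If the conformal gauge of $X$ contains a $Q$-regular metric supporting a $\min\{Q,2\}$-Poincar\'e inequality, then
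\[
\dAR H_0\leq Q-1.
\]
\end{theorem}

\subsection{Main examples}

\begin{proposition}\label{prop:examples}
The spaces in Examples \ref{ex:carpet}--\ref{ex:menger} satisfy Assumptions \ref{ass:A} and \ref{ass:B}. For $\bM_3$, the set $H_0$ is the standard Sierpi\'nski carpet.
\end{proposition}

\begin{proof}
\emph{Planar carpets and Menger curves.} Here $X\subseteq[0,1]^k$ with $k\in\{2,3\}$. Let $\cG$ be the symmetry group of $[0,1]^k$ and $\partial X=X\setminus(0,1)^k$. Assumption \ref{ass:A} is clear. Put $H_j=X\cap\{x_k=j\}$ for $j=0,1$.

There is a box $P=\prod_i[a_i,b_i]\subseteq(0,1)^k$ whose interior meets $X$ and whose $(k-2)$-dimensional faces miss $X$. For $k=2$ this holds because $X$ has zero area. For $\bM_L$ take $P=[t,1-t]^3$ with $t=1/(2L)$. Its edges run through tunnels removed in the second step, and its interior contains $(1/L,1/L,1/L)\in X$.

These properties survive small perturbations of $P$. So we may assume that
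\[
a_i\in L^{-n}\Z-L^{-n-1},\qquad b_i\in L^{-n}\Z+L^{-n-1},
\]
where $L^{-n}$ is much smaller than the sides of $P$, than the distance from $P$ to $\partial X$, and than the distance from the $(k-2)$-dimensional faces of $P$ to $X$.

Let $n_0=n+1$ and $R=X\cap P$, and let $U$ be the union of the level $n_0$ cells that meet $\operatorname{bd}P$. Each such cell has exactly one facet in $\operatorname{bd}P$, and cells belonging to different facets of $P$ are disjoint. Near the facet $\{x_k=b_k\}$ set
\[
\Pi(x)=\big(T(L^{n_0}x_1),\dots,T(L^{n_0}x_{k-1}),L^{n_0}|x_k-b_k|\big),\qquad T(s)=\dist(s,2\Z).
\]
Define $\Pi$ in the same way near the other facets. Then $H=X\cap\operatorname{bd}P$ and $U'=\{x\in X:\dist(x,\operatorname{bd}P)<L^{-n_0}\}$. This gives \ref{B1} and \ref{B3}.

A point of $H$ on the facet $\{x_k=b_k\}$ lies in a level $n$ cell, on the interface between its first and second layers of subcells. The first layer is on the side of $P$. In both examples, every subcell of the second layer sits on top of a subcell of the first. Hence the point lies in a subcell of the first layer. The other facets are symmetric. This proves \ref{B2}, and it also shows that $R$ is a union of level $n_0$ cells.

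\smallskip
\emph{Pentagonal carpet.} We use the following facts from \cite[Sections 6--7]{AE}. The maps $F_i$ are similarities of ratio $1/2$. The dihedral group $\cG$ acts by isometries, and adjacent cells are glued by reflections in $\cG$. Cells of level $n$ intersect as the pentagons of $\mathcal P_n$ do, and disjoint ones are at distance at least $c2^{-n}$. The last fact is the folding argument of \cite[Theorem 6.1]{AE}: a path in $G_{n+m}$ between disjoint pentagons of $\mathcal P_n$ folds onto a path joining disjoint sides of one pentagon, so its length is at least $2^{m-1}$.

With $\partial X$ the union of the five sides, Assumption \ref{ass:A} follows. Let $H_0$ be one side and $H_1$ the union of the two sides disjoint from it.

Take a vertex $a$ of some $\mathcal P_n$ that is surrounded by four cells contained in $X^\circ$. Let $R$ be the union of the four level $n+1$ cells at $a$. Then $H=\operatorname{bd}R$ consists of eight spokes, which form four disjoint arcs running from hole to hole. By induction on $m\geq n+2$, a level $m$ cell that meets $H$ does so in exactly one side. Along each arc these cells form two rows, in which non-consecutive cells are disjoint.

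Choose $n_0\geq n+2$ so large that level $n_0$ cells meeting different arcs are disjoint, and let $U$ be the union of the level $n_0$ cells meeting $H$. Orient $H_0$, and orient the level $n_0$ sides along each arc alternately. On a cell $K\subseteq U$, let $\Pi$ be the inverse of the cell map onto $K$ that takes $H_0$ to $K\cap H$ preserving orientation. Adjacent cells are mirror images, so these maps agree on overlaps.

Every cell containing a point of $U'$ meets $H$, so $U'$ is open. Thus \ref{B1} and \ref{B2} hold. A level $m$ cell disjoint from $H$ is disjoint from all level $m+1$ cells that meet $H$, which gives \ref{B3}.

\smallskip
\emph{Connectedness of $X\setminus H_0$.} In all the examples, a cell is connected and contains its edges. Any two cells of the same level are joined by a chain of cells in which consecutive ones share a facet. The union of the edges of a cell stays connected when $H_0$ is removed, and for consecutive cells these sets still intersect. Finally, each point outside $H_0$ lies in a cell disjoint from $H_0$.
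\end{proof}

\begin{proposition}\label{prop:dim}
The spaces in Theorem \ref{thm:main} have $\dAR X<2$. Moreover, $2<\dAR\bM_3<8/3$.
\end{proposition}

\begin{proof}
Planar generalized carpets are Ahlfors regular of dimension less than $2$. In the other cases we exhibit weights that are admissible for the curves from $H_0$ to $H_1$ and whose $p$-mass tends to $0$. By Theorem \ref{thm:AE} and the monotonicity of modulus, this gives $\dAR X<p$.

For $\bM_L$, the $i$-th horizontal layer has $N_i$ cubes, where $N_1=N_L=4L-4$ and $N_i=4$ otherwise. Choose $\lambda_i\geq0$ with sum $1$. Give a level $n$ cell the weight $\lambda_{i_1}\cdots\lambda_{i_n}$, where $i_j$ is the layer of its $j$-th letter. This weight is admissible, and its $p$-mass is $(\sum_iN_i\lambda_i^p)^n$.
\begin{itemize}
\item For $L\geq6$ take $p=2$ and $\lambda_i$ proportional to $1/N_i$. The base is $(\sum_i1/N_i)^{-1}<1$.
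\item For $L=3$ take $p=8/3$ and $\lambda=(2/7,3/7,2/7)$. The base is $16(2/7)^{8/3}+4(3/7)^{8/3}<0.99$.
\end{itemize}
Also, $\bM_3$ contains the product of $[0,1]$ with the square of the ternary Cantor set. Hence $\dAR\bM_3\geq1+\log4/\log3>2$; see \cite[Section 4.1]{MT}.

For the pentagonal carpet we assign values to the vertices of $\mathcal P_n$. Start with $0$ at the ends of $H_0$ and $1$ at the other three vertices. Suppose that a pentagon has vertex values $a=(a_i)_{i\in\Z/5}$ with mean $\bar a$. Give its midpoints the values $m_i=(a_i+a_{i+1})/2$, and give the inner ends of its spokes the values $\frac35m_i+\frac25\bar a$. Put $D(a)=\sum_i(a_i-a_{i+1})^2$. The sum of $D$ over the five new pentagons is
\[
\tfrac12D(a)+\tfrac8{25}\sum_i(m_i-\bar a)^2+\tfrac9{25}D(m).
\]
This quadratic form is circulant and vanishes on constants. On the eigenspace of $D$ with eigenvalue $\kappa=(5\pm\sqrt5)/2$ it equals
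\[
\Big[\frac12+\Big(1-\frac\kappa4\Big)\Big(\frac8{25\kappa}+\frac9{25}\Big)\Big]D(a)\leq0.9\,D(a).
\]
Give each level $n$ cell the oscillation of the values at its vertices as its weight. The values are $0$ along $H_0$ and $1$ along $H_1$, and intersecting cells share a vertex. So this weight is admissible, and its $2$-mass is at most $C\,0.9^n$.
\end{proof}

\section{An invariant energy}\label{sec:energy}

From now until the end of the proof of Theorem \ref{thm:mirror}, $X$ satisfies Assumptions \ref{ass:A} and \ref{ass:B}, and $\theta$ is a metric as in that theorem, with regular measure $\mu$. It is $Q$-Loewner, and by \ref{L1} we may take it to be geodesic. We write $p=\min\{Q,2\}$, so that $Q-1<p\leq Q$.

\subsection{Sobolev functions on cells}
By \ref{A3} and quasisymmetry, each cell contains a $\theta$-ball of radius comparable to its $\theta$-diameter, disjoint from the boundaries of all cells of the same or lower level. Moreover, a cell and its children have comparable $\theta$-diameters. Hence cell boundaries are porous, and so $\mu$-null, and the cells are $Q$-regular with uniform constants.

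The cell maps are uniformly quasisymmetric with respect to $\theta$. By \ref{L3}, the cells are therefore $Q$-Loewner, and
\begin{equation}\label{eq:quasiinv}
\int_Ag_{u\circ\phi}^Q\,d\mu\asymp\int_{\phi(A)}g_u^Q\,d\mu
\end{equation}
for all $u\in W$, uniformly over all cell maps $\phi$. Here we used that the minimal weak upper gradients computed in $X$ and in a cell agree on the interior of the cell.

\begin{lemma}\label{lem:glue}
If $u$ is continuous on $X$ and $u\circ F_w\in W$ for all words $w$ of some length $n$, then $u\in W$.
\end{lemma}

\begin{proof}
By \ref{L3}, $u$ is a Sobolev function on $X_w$. Let $g_w$ be its minimal weak upper gradient there, extended by zero. By \ref{L2}, the cells support a $q$-Poincar\'e inequality with $q<Q$. Put $G_w=(\mathsf Mg_w^q)^{1/q}\in L^Q(X)$, where $\mathsf M$ is the maximal operator of $X$.

For $x,y\in X_w$ and $\ell=\theta(x,y)$, the usual telescoping argument in $X_w$ gives
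\[
|u(x)-u(y)|\leq C\sum_{z\in\{x,y\}}\sum_{j\geq0}2^{-j}\ell\Big(\fint_{B(z,C2^{-j}\ell)}g_w^q\,d\mu\Big)^{1/q}.
\]
Any rectifiable curve $\gamma$ in $X$ from $x$ to $y$ has length at least $2^{-j-1}\ell$ in $B(z,2^{-j}\ell)\setminus B(z,2^{-j-1}\ell)$. On this annulus, $G_w$ dominates the corresponding average up to a constant. Thus $|u(x)-u(y)|\leq C\int_\gamma G_w\,ds$.

By cutting at last exit times, every curve splits into at most $N^n$ pieces, each having both endpoints in a common cell. So $C\sum_wG_w$ is an upper gradient of $u$.
\end{proof}

\subsection{Invariant norms}

\begin{proposition}\label{prop:norm}
There is a measurable family of inner product norms $|\cdot|$ on the spaces $T_x^*$, uniformly comparable to $|\cdot|_\theta$, such that the measures $\en u=|\nabla u|^Q\mu$ satisfy
\begin{equation}\label{eq:inv}
\en{u\circ\phi}(A)=\en u(\phi(A))
\end{equation}
for all $u\in W$, all cell maps $\phi$ and all Borel sets $A$.
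\end{proposition}

\begin{proof}
Let $J_\phi$ be the density of the measure $A\mapsto\mu(\phi(A))$. By \eqref{eq:quasiinv},
\[
|\nabla(u\circ\phi)|_\theta^Q\asymp J_\phi\cdot|\nabla u|_\theta^Q\circ\phi\quad\text{a.e.}
\]
If $u_1,\dots,u_k$ are the coordinates of a chart containing $\phi(x)$, define the linear map $\phi^*:T^*_{\phi(x)}\to T_x^*$ by $\nabla u_i\mapsto\nabla(u_i\circ\phi)$. Apply the comparison above to $u-\sum c_iu_i$ with rational $c_i$. It follows that $\nabla(u\circ\phi)=\phi^*\nabla u$ a.e.\ for each $u\in W$, and that $D_\phi=J_\phi^{-1/Q}\phi^*$ distorts norms by a uniformly bounded factor. It is onto, because every Lipschitz function with compact support in $X^\circ$ has the form $u\circ\phi$ with $u\in W$.

Consider the germs of the maps $\gamma=\phi_2\circ\phi_1^{-1}$, with $\phi_1,\phi_2$ cell maps, at points lying on no cell boundary. They form a groupoid. Indeed, two cells containing such a point are nested, and $\phi_2^{-1}\circ\phi_3$ is a cell map when $\phi_3(X)\subseteq\phi_2(X)$, by \ref{A2}.

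There are countably many such maps $\gamma$. So, outside an invariant null set, $D_\gamma=D_{\phi_1}^{-1}D_{\phi_2}:T^*_{\gamma(x)}\to T^*_x$ depends only on the germ and obeys the chain rule. The norms
\[
\|\xi\|_x=\sup_\gamma|D_\gamma^{-1}\xi|_\theta,
\]
with the supremum over all germs at $x$, are uniformly comparable to $|\cdot|_\theta$. They make each $D_\gamma$ an isometry.

Let $|\cdot|$ be the norm whose unit ball is the John ellipsoid of $\|\cdot\|_x$. This choice is measurable and commutes with linear isometries, and it changes the norm by a factor depending only on the dimension. Now \eqref{eq:inv} is the change of variables formula.
\end{proof}

Put $\cA(\xi)=|\xi|^{Q-2}\xi$ and
\[
\cE(u)=\en u(X),\qquad\cE(u;\psi)=\int_X\cA(\nabla u)\cdot\nabla\psi\,d\mu.
\]
We say that $u\in W$ is \emph{harmonic} in an open set $V$ if $\cE(u;\psi)=0$ for all $\psi\in W_0(V)$. It is \emph{subharmonic} if $\cE(u;\psi)\leq0$ for all non-negative such $\psi$. Harmonic functions are quasiminimizers. Differentiating \eqref{eq:inv} gives
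\begin{equation}\label{eq:inv2}
\int_{\phi(X)}\cA(\nabla u)\cdot\nabla\psi\,d\mu=\cE(u\circ\phi;\psi\circ\phi).
\end{equation}
We will use the elementary inequalities
\begin{equation}\label{eq:mono}
\begin{aligned}
(\cA(\xi)-\cA(\xi'))\cdot(\xi-\xi')&\geq c\,(|\xi|+|\xi'|)^{Q-2}|\xi-\xi'|^2,\\
|\cA(\xi)-\cA(\xi')|&\leq C(|\xi|+|\xi'|)^{Q-2}|\xi-\xi'|.
\end{aligned}
\end{equation}

If $u\in W$ is continuous and $u\leq0$ on $\operatorname{bd}V$, then $u_+1_V\in W_0(V)$, since it is the limit of $(u-\varepsilon)_+1_V$. Testing with such functions gives the \emph{comparison principle}: if $u_1,u_2\in W$ are continuous, harmonic in $V\neq X$, and $u_1\leq u_2$ on $\operatorname{bd}V$, then $u_1\leq u_2$ in $V$.

Finally, the reference measure can be changed. If $\nu$ and $\mu$ are mutually absolutely continuous, put $|\xi|_\nu=(d\mu/d\nu)^{1/Q}|\xi|$. Using $|\cdot|_\nu$ and $\nu$ in place of $|\cdot|$ and $\mu$ leaves $\Gamma$ and $\cE$ unchanged.

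\section{Linear functions}\label{sec:linear}

\subsection{The blow-up}

\begin{proposition}\label{prop:linear}
There are a geodesic $Q$-Loewner metric $\rho$ in the gauge of $X$, with regular measure $\nu$, and a $\rho$-Lipschitz function $f$ that is harmonic in $X^\circ$ and satisfies $\en f=\nu$. Moreover, for some $\Lambda$, inequality \eqref{eq:cap} holds in $(X,\rho,\nu)$ whenever $B(x,\Lambda r)\subseteq X^\circ$.
\end{proposition}

\begin{proof}
\emph{Step 1: choice of cells.} Take a non-constant $\theta$-Lipschitz function $u$. For $|w|=n\geq1$, let $u_w$ minimize $\cE$ over $u+W_0(X_w^\circ)$. Put $u_n=u+\sum_{|w|=n}(u_w-u)$. Then $u_n$ is harmonic in each $X_w^\circ$, and $\cE(u_n)\leq\cE(u)$. By the maximum principle, $|u_n-u|\leq\osc_{X_w}u$ on $X_w$. Hence $u_n\to u$ in $L^\infty$ and weakly in $W$. By uniform convexity, $\nabla u_n\to\nabla u$ in $L^Q$.

Let $a_w$ be the mean of $|\nabla u|$ over $X_w$. By martingale convergence,
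\[
\sum_{|w|=n}\int_{X_w}\big||\nabla u_n|-a_w\big|^Q\,d\mu\to0.
\]
Since $\nabla u\not\equiv0$, there is $\kappa>0$ such that the level $n$ cells with $a_w>\kappa$ have total measure bounded below for large $n$. So we can choose words $w(n)$ of length $n$ with
\begin{equation}\label{eq:goodcell}
a_{w(n)}>\kappa,\qquad\fint_{X_{w(n)}}\big||\nabla u_n|-a_{w(n)}\big|^Q\,d\mu\to0.
\end{equation}

\emph{Step 2: the limit.} Write $\phi_n=F_{w(n)}$ and $r_n=\diam_\theta X_{w(n)}$. Fix $o\in X$ and put
\[
\theta_n=\frac{\theta(\phi_n\,\cdot\,,\phi_n\,\cdot\,)}{r_n},\qquad\mu_n(A)=\frac{\mu(\phi_n(A))}{r_n^Q},\qquad f_n=\frac{u_n\circ\phi_n-u(\phi_n(o))}{a_{w(n)}r_n}.
\]
The $f_n$ are uniformly bounded, and they are harmonic in $X^\circ$ by \eqref{eq:inv2}. By \eqref{eq:inv} and \eqref{eq:goodcell}, $\en{f_n}-\mu_n\to0$ in total variation.

Pass to a subsequence along which $\theta_n$ converges uniformly to a metric $\rho$ in the gauge, and $\mu_n$ converges weakly to a measure $\nu$. Then $\nu$ is $Q$-regular for $\rho$. By \ref{L5} we may also assume that $f_n\to f$ weakly in $W$ and locally uniformly in $X^\circ$.

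Let $\zeta\geq0$ be Lipschitz with compact support in $X^\circ$. Testing the equations for $f_n$ and $f_m$ with $\zeta(f_n-f_m)$ gives
\[
\int\zeta\,(\cA(\nabla f_n)-\cA(\nabla f_m))\cdot\nabla(f_n-f_m)\,d\mu\leq C_\zeta\sup_{\operatorname{supp}\zeta}|f_n-f_m|\to0.
\]
By \eqref{eq:mono}, and H\"older's inequality when $Q<2$, we get $\nabla f_n\to\nabla f$ in $L^Q_{\rm loc}(X^\circ)$. Hence $f$ is harmonic in $X^\circ$, and $\mu_n\to\en f$ in total variation on compact subsets of $X^\circ$. In particular $\nu=\en f$ on $X^\circ$.

Apply \ref{L3} to the identity map. It shows that $(X,\rho,\nu)$ is $Q$-Loewner with the same Sobolev space $W$, and that $\nu$ and $\mu$ are mutually absolutely continuous. It also shows that $|\nabla\psi|_\nu$ is comparable to the minimal weak upper gradient of $\psi$ with respect to $\rho$. Thus $\nu(\partial X)=0$ and $|\nabla f|_\nu=1$ a.e., and $f$ is $\rho$-Lipschitz by \ref{L1}.

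\emph{Step 3: the capacity inequality.} Let $\Lambda$ be the constant in \ref{L4} for $\theta$. Suppose that $B_\rho(x,4\Lambda r)\subseteq X^\circ$, and put $B=B_\rho(x,3\Lambda r)$. Let $E,E'\subseteq B_\rho(x,r)$ be continua of $\rho$-diameter at least $\varepsilon r$, and let $\psi\in W$ be continuous.

Since $\theta$ is geodesic, the ball $B_\theta(\phi_n(x),2\Lambda rr_n)$ lies in $\phi_n(B)$ for large $n$. Apply \eqref{eq:cap} to $\psi\circ\phi_n^{-1}$, cut off outside this ball. By \eqref{eq:inv},
\[
c(\varepsilon)r^{Q-p}\big(\min_E\psi-\max_{E'}\psi\big)_+^p\leq\int_B|\nabla\psi|_{\mu_n}^p\,d\mu_n=\int_B|\nabla\psi|^p\Big(\frac{d\mu_n}{d\mu}\Big)^{1-p/Q}d\mu.
\]
We know that $d\mu_n/d\mu\to d\nu/d\mu$ in $L^1(B,\mu)$. By H\"older's inequality, the right-hand side converges to $\int_B|\nabla\psi|_\nu^p\,d\nu$.

Finally, replace $\rho$ by a biLipschitz equivalent geodesic metric. This affects only the constants.
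\end{proof}

From now on, balls, diameters and Lipschitz constants refer to $\rho$ unless $d$ is indicated. Integrals are taken with respect to $\nu$, and $|\cdot|$ means $|\cdot|_\nu$. Thus $|\nabla f|=1$ a.e.

\subsection{Level sets and positivity}

\begin{lemma}\label{lem:level}
If $B(x,2r)\subseteq X^\circ$, $t\in\mathbb R$ and $s>0$, then
\begin{align}
\nu\big(B(x,r)\cap\{|f-t|<s\}\big)&\leq Cs\,r^{Q-1},\label{eq:thin}\\
\sup_{B(x,r)}f&\geq f(x)+cr.\label{eq:growth}
\end{align}
\end{lemma}

\begin{proof}
Let $\zeta\geq 0$ be a $C/r$-Lipschitz cutoff that equals $1$ on $B(x,r)$ and is supported in $B(x,2r)$. Let $T$ be $f-t$ truncated to $[-s,s]$. Testing with $\zeta T$ gives
\[
\int_{\{|f-t|<s\}}\zeta\,d\nu=-\int T\,\cA(\nabla f)\cdot\nabla\zeta\,d\nu\leq Cs\,r^{Q-1},
\]
which proves \eqref{eq:thin}.

Taking $t=f(x)$ and using the regularity of $\nu$, we see that the oscillation of $f$ on a ball is at least a constant times its radius. Put $S=\sup_{B(x,r)}f$. Harnack's inequality \ref{L5} for $S-f$ gives $cr\leq\osc_{B(x,r/\Lambda)}f\leq C(S-f(x))$.
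\end{proof}

The next lemma is the strong comparison principle mentioned in the introduction.

\begin{lemma}\label{lem:positive}
There are $\Lambda'\geq1$ and $b\in(0,1)$ with the following property. Let $u\in W$ be continuous and subharmonic in $B(x,\Lambda'r)\subseteq X^\circ$. Let $M\in\mathbb R$, and suppose that $\omega=M-f-u\geq0$ in this ball. If $\omega\geq a>0$ on a continuum $E\subseteq B(x,r)$ with $\diam E\geq r/4$, then $\omega\geq ba$ on $B(x,r)$.
\end{lemma}

\begin{proof}
Take $\Lambda'=5\Lambda$, with $\Lambda$ from Proposition \ref{prop:linear}. Dividing $\rho$ and all functions by $r$, and $\nu$ by $r^Q$, we may assume that $r=1$. Put
\[
\Phi(t)=t^2(1+t)^{Q-2},\qquad s=\max\{Q,2\}.
\]
Then $p\leq t\Phi'(t)/\Phi(t)\leq s$. So $\Phi(t)/t^p$ is non-decreasing and $\Phi(t)/t^s$ is non-increasing.

Let $\beta=\cA(-\nabla f)-\cA(\nabla u)$. Since $|\nabla f|=1$, we have $|\nabla f|+|\nabla u|\asymp1+|\nabla\omega|$. Hence \eqref{eq:mono} gives
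\begin{equation}\label{eq:structure}
\beta\cdot\nabla\omega\geq c\,\Phi(|\nabla\omega|),\qquad|\beta|\,|\nabla\omega|\leq C\,\Phi(|\nabla\omega|),
\end{equation}
and $\beta=0$ where $\nabla\omega=0$. Moreover, $\int\beta\cdot\nabla\psi\,d\nu\geq0$ for all non-negative $\psi\in W_0(B(x,\Lambda'))$.

Fix $y\in B(x,1)$ and $m>\omega(y)$. Let $V$ be the component of $B(x,2)\cap\{\omega<m\}$ that contains $y$. Suppose that $\overline V\subseteq B(x,2)$. Then we may test with $(m-\omega)1_V$, and \eqref{eq:structure} shows that this function has zero gradient. This is impossible, since it is continuous and non-constant. Thus $E'=\overline V\subseteq B(x,3)$ is a continuum of diameter at least $1$ on which $\omega\leq m$.

Put $\bar\omega=\omega_++m$ and $G(t)=t/\Phi(t)$. Note that $-G'\geq(p-1)/\Phi$. Let $0\leq\zeta\leq1$ be a $1$-Lipschitz cutoff that equals $1$ on $B(x,3\Lambda)$ and vanishes outside $B(x,4\Lambda)$. Testing with $\zeta^sG(\bar\omega)$ and using \eqref{eq:structure}, we get
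\[
\int\zeta^s\frac{\Phi(|\nabla\omega|)}{\Phi(\bar\omega)}\,d\nu\leq C_1\int_{\{\nabla\omega\neq0\}}\zeta^{s-1}\frac{\bar\omega}{|\nabla\omega|}\frac{\Phi(|\nabla\omega|)}{\Phi(\bar\omega)}\,d\nu
\]
with $C_1\geq1$. The left-hand side is finite.

Where $\zeta>0$, put $\lambda=2C_1/\zeta\geq 1$. The points with $|\nabla\omega|\geq\lambda\bar\omega$ contribute at most half of the left-hand side. At the other points, since $\Phi(t)/t$ is increasing, the integrand on the right is at most
\[
\zeta^{s-1}\frac{\Phi(\lambda\bar\omega)}{\lambda\Phi(\bar\omega)}\leq(\zeta\lambda)^{s-1}=(2C_1)^{s-1}.
\]
So the left-hand side is bounded by a constant. Since $(t/t')^p\leq1+\Phi(t)/\Phi(t')$ for all $t,t'>0$, we conclude that
\[
\int_{B(x,3\Lambda)}|\nabla\log\bar\omega|^p\,d\nu\leq C.
\]
Now $\bar\omega\geq a$ on $E$ and $\bar\omega\leq2m$ on $E'$. Inequality \eqref{eq:cap}, applied to $\log\bar\omega$ and the ball $B(x,3)$, gives $\log(a/2m)\leq C$. Let $m$ decrease to $\omega(y)$.
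\end{proof}

\section{Failure of the Loewner property}\label{sec:proof}

\subsection{The barrier}
Let $h_0$ minimize $\cE$ subject to the boundary values $0$ on $H_0$ and $1$ on $H_1$. It is harmonic in $X\setminus(H_0\cup H_1)$ and takes values in $[0,1]$. By \ref{L5} it is continuous on $X$.

It is also subharmonic in $X\setminus H_1$. Indeed, let $\psi\geq0$ be a bounded test function for this set. Testing with $\psi\min\{h_0/\varepsilon,1\}$ gives
\[
\int\min\{h_0/\varepsilon,1\}\,\cA(\nabla h_0)\cdot\nabla\psi\,d\nu\leq0,
\]
and we let $\varepsilon\to0$.

Define
\[
h=h_0\circ\Pi\ \text{ on }U,\qquad h=1\ \text{ on }X\setminus U,\qquad\tilde h=h\,1_R.
\]

\begin{lemma}\label{lem:barrier}
The functions $h$ and $\tilde h$ are continuous and belong to $W$. The function $h$ is harmonic in $U'\setminus H$, and $\tilde h$ is subharmonic in $U'$.
\end{lemma}

\begin{proof}
By \ref{B1}, $h=1$ on $\operatorname{bd}U$ and $h=0$ on $\operatorname{bd}R$, so both functions are continuous. On each level $n_0$ cell, each of them is either constant or equal to $h_0\circ\Pi$. Thus Lemma \ref{lem:glue} applies.

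For a level $n_0$ cell $K\subseteq U$, let $\phi_K=(\Pi|_K)^{-1}$. By \eqref{eq:inv2},
\[
\cE(h;\psi)=\sum_{K\subseteq U}\cE(h_0;\psi\circ\phi_K),\qquad\cE(\tilde h;\psi)=\sum_{K\subseteq R\cap U}\cE(h_0;\psi\circ\phi_K).
\]
If $\psi$ has compact support in $U'$, then $\psi\circ\phi_K$ has compact support in $X\setminus H_1$. If the support of $\psi$ also avoids $H$, then that of $\psi\circ\phi_K$ also avoids $H_0$. The claims follow from the properties of $h_0$.
\end{proof}

\subsection{The boundary argument}

\begin{proposition}\label{prop:flat}
There are cell maps $\phi_n$ with $\phi_n(X)\subseteq R$ such that $r_n=\diam\phi_n(X)$ tends to $0$ and
\[
\osc_{\phi_n(H_0)}f=o(r_n).
\]
\end{proposition}

\begin{proof}
Put $M=\max_Rf$ and $v=M-f$. If $y\in R\setminus H$, the ball $B(y,\rho(y,H))$ is connected and misses $\operatorname{bd}R$, so it lies in $R$. By \eqref{eq:growth},
\begin{equation}\label{eq:vlower}
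v(y)\geq c\,\rho(y,H)\qquad\text{for all }y\in R.
\end{equation}
In particular, $v(x_0)=0$ at some point $x_0\in H$.

\smallskip
\emph{Step 1: comparison on both sides of the mirror.} We claim that
\begin{equation}\label{eq:tau}
\tau:=\limsup_{\substack{y\in R\setminus H\\\rho(y,H)\to0}}\frac{h(y)}{v(y)}\in(0,\infty).
\end{equation}
On $H$ we have $h=0\leq v$. Outside $U'$ we have $h=1$. By \eqref{eq:vlower}, $v$ is bounded below by a positive constant on $R\setminus U'$. The comparison principle in the open sets $(U'\cap R)\setminus H$ and $U'\setminus R$ therefore gives
\[
h\leq Cv\ \text{ on }R,\qquad-v\leq Ch\ \text{ on }X\setminus R.
\]
The first inequality shows that $\tau<\infty$.

For small $r$, \eqref{eq:growth} provides $y'\in B(x_0,r)$ with $-v(y')\geq cr$. Then $y'\notin R$, and so $h(y')\geq cr$. When $r$ is small, $y'$ lies in a level $n_0$ cell of $U$ that contains $x_0$. By \ref{B2}, $x_0$ also lies in a level $n_0$ cell $K\subseteq R\cap U$.

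Let $y=(\Pi|_K)^{-1}(\Pi(y'))$. Then $d(y,x_0)=d(y',x_0)$. By quasisymmetry $\rho(y,x_0)\leq Cr$, and hence $v(y)\leq Cr$. On the other hand, $h(y)=h(y')\geq cr$, so in particular $y\in R\setminus H$. Letting $r\to0$ gives $\tau>0$.

\smallskip
\emph{Step 2: the extremal cells.} Choose $y_n\in R\setminus H$ with $\rho(y_n,H)\to0$ and $h(y_n)/v(y_n)\to\tau$. For large $n$ we have $y_n\in U'$, so $y_n$ lies in a level $n_0$ cell contained in $R\cap U$. Among the cells in $R\cap U$ that contain $y_n$ and meet $H$, take one of maximal level $m_n$. By \ref{B3}, it is the image of a cell map $\phi_n$ with $\phi_n^{-1}(H)=H_0$.

By maximality and \ref{B3}, $d(y_n,H)\geq cL^{-m_n-1}$. Therefore $m_n\to\infty$, so $r_n\to0$, and
\begin{equation}\label{eq:c0}
d(\phi_n^{-1}(y_n),H_0)\geq c_0>0.
\end{equation}

Let $t_n$ be the supremum of $h/v$ over $\{y\in R:0<\rho(y,H)<2r_n\}$. Then $t_n\to\tau$. Put
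\[
\omega_n=v-\tilde h/t_n,\qquad\Omega_n=\{v>0\}\cap\{\rho(\,\cdot\,,H)<2r_n\}.
\]
For large $n$ we have $\Omega_n\subseteq U'$, so $\tilde h/t_n$ is subharmonic in $\Omega_n$. Moreover,
\begin{equation}\label{eq:touch}
\omega_n\geq0\ \text{ in }\Omega_n,\qquad\omega_n=v\ \text{ on }H,\qquad\omega_n(y_n)=o(v(y_n)).
\end{equation}

We claim that these maps $\phi_n$ satisfy the proposition. If not, then along a subsequence $\osc_{\phi_n(H_0)}f\geq\kappa r_n$ for some $\kappa>0$. In the rest of the proof, constants may depend on $\kappa$ but not on $n$.

Let $z_n$ maximize $v$ over $\phi_n(H_0)$. Since $v\geq0$ on $H$ and $v$ is Lipschitz,
\begin{equation}\label{eq:zn}
v(z_n)\geq\kappa r_n,\qquad v(y_n)\leq v(z_n)+Cr_n\leq Cv(z_n).
\end{equation}

\smallskip
\emph{Step 3: joining $z_n$ to $y_n$.} We construct a continuum $Z_n\subseteq\phi_n(X)$ that contains $z_n$ and $y_n$ and on which $v\geq cr_n$.

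The maps $\phi_n:(X,d)\to(X,\rho/r_n)$ are equicontinuous. So there is a fixed level $j$ such that $v\geq\kappa r_n/2$ on $\phi_n(K_n)$, where $K_n$ is a level $j$ cell containing $\phi_n^{-1}(z_n)$. By \ref{A3}, $K_n$ contains a point at $d$-distance at least $c_1=cL^{-j}$ from $H_0$.

The set $X\setminus H_0$ is a connected open subset of a locally connected continuum. Hence there is a continuum $Z\subseteq X\setminus H_0$ containing all points at $d$-distance at least $\min\{c_0,c_1\}$ from $H_0$. It meets $K_n$, and it contains $\phi_n^{-1}(y_n)$ by \eqref{eq:c0}.

Cover $Z$ by cells of a fixed level that are disjoint from $H_0$. Their images under $\phi_n$ miss $H$, so \ref{B3} gives $d(\phi_n(Z),H)\geq cL^{-m_n}$. By quasisymmetry, $\rho(\phi_n(Z),H)\geq cr_n$. Thus $v\geq cr_n$ on $\phi_n(Z)$ by \eqref{eq:vlower}. We take $Z_n=\phi_n(K_n\cup Z)$.

\smallskip
\emph{Step 4: propagation of positivity.} Since $v$ is Lipschitz, we can fix $\delta>0$ so small that $\sigma=\delta r_n$ has the following properties:
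\begin{itemize}
\item $B(y,\Lambda'\sigma)\subseteq\Omega_n$ for every $y\in Z_n$;
\item $v\geq v(z_n)/2$ on $B(z_n,\sigma)$;
\item $\diam\phi_n(H_0)>2\sigma$.
\end{itemize}
The continuum $\phi_n(H_0)$ then has a subcontinuum of diameter at least $\sigma/4$ inside $B(z_n,\sigma)$. On this subcontinuum $\omega_n=v\geq v(z_n)/2$. By Lemma \ref{lem:positive}, $\omega_n\geq b\,v(z_n)/2$ on $B(z_n,\sigma)$.

The set $Z_n$ is connected and has diameter at most $r_n$, and $\rho$ is doubling. So there are points $z_n=\xi_0,\xi_1,\dots,\xi_k=y_n$ of $Z_n$ with $\rho(\xi_i,\xi_{i+1})<\sigma/2$, where $k$ is bounded independently of $n$. Each intersection $B(\xi_i,\sigma)\cap B(\xi_{i+1},\sigma)$ contains a geodesic segment of length $\sigma/4$. Applying Lemma \ref{lem:positive} $k$ more times and using \eqref{eq:zn}, we get
\[
\omega_n(y_n)\geq b^{k+1}v(z_n)/2\geq c\,v(y_n).
\]
This contradicts \eqref{eq:touch}.
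\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{thm:mirror}]
Let $\phi_n$ and $r_n$ be as in Proposition \ref{prop:flat}. Along a subsequence, the metrics $r_n^{-1}\rho(\phi_n\,\cdot\,,\phi_n\,\cdot\,)$ converge uniformly to a metric $\rho_\infty$ in the gauge of $X$.

Let $0<s<r\leq1$. Suppose that $x_1,\dots,x_k\in H_0$ are $s$-separated for $\rho_\infty$ and lie in a $\rho_\infty$-ball of radius $r$. For large $n$, the balls $B(\phi_n(x_i),sr_n/4)$ are disjoint and lie in one ball of radius $3rr_n$, whose double is contained in $X^\circ$. On all of them we have $|f-f(\phi_n(x_1))|<Csr_n$, because $f$ is Lipschitz and $\osc_{\phi_n(H_0)}f=o(r_n)$. By \eqref{eq:thin},
\[
k\,(sr_n)^Q\leq C\,sr_n\,(rr_n)^{Q-1},
\]
that is, $k\leq C(r/s)^{Q-1}$. So $(H_0,\rho_\infty)$ has Assouad dimension at most $Q-1$, and $\dAR H_0\leq Q-1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
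Suppose that the gauge of $X$ contains a $Q$-Loewner metric. Then $Q=\dAR X<2$ by Proposition \ref{prop:dim}. By Proposition \ref{prop:examples}, Theorem \ref{thm:mirror} applies and gives $\dAR H_0\leq Q-1<1$. This is impossible for a continuum, which proves (1).

By Theorem \ref{thm:AE}, a metric attaining the conformal dimension would be Loewner, so (2) follows. A $Q$-regular metric with a curve family of positive $Q$-modulus would attain the conformal dimension, so (3) follows as well.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sponge}]
Suppose that a $Q$-regular metric in the gauge supports a $2$-Poincar\'e inequality. By Proposition \ref{prop:dim} we have $Q>2$. Hence the metric is $Q$-Loewner, and $Q=\dAR\bM_3<8/3$. By Theorem \ref{thm:mirror} and Proposition \ref{prop:examples}, the conformal dimension of the standard carpet is less than $5/3$. This contradicts the rigorous lower bound of Kwapisz \cite{Kw}, by which that dimension exceeds $1.7$.
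\end{proof}

\section{Some further remarks}\label{sec:further}

The obstruction found here is not topological. Cheeger and Eriksson-Bique \cite{CEB} constructed Loewner spaces of dimension less than $2$ that are homeomorphic to the carpet. Our proof uses that the local mirrors enclose a region, with all its corners hidden in holes.

We have not decided whether $\bM_3$ is quasisymmetric to a Loewner space. The $2$-Poincar\'e inequality is needed only for Lemma \ref{lem:positive}. The equation for the difference $\omega$ has quadratic growth at small gradients, and when $Q>2$ a $Q$-Poincar\'e inequality does not control this regime. A proof of that lemma in all Loewner spaces would give non-attainment for $\bM_3$ with no other change. We have also not treated $\bM_4$, $\bM_5$ or the higher dimensional sponges.

The pillow space of \cite{AE}, studied further by David and Eriksson-Bique \cite{DE}, has no holes in which to hide corners. Its attainment problem is not addressed by our criterion.

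\begin{thebibliography}{99}

\bibitem{AE}
{\sc Anttila, R., and Eriksson-Bique, S.}
The Combinatorial Loewner Property and super-multiplicativity inequalities for symmetric self-similar metric spaces.
arXiv:2408.15692.

\bibitem{AE2}
{\sc Anttila, R., and Eriksson-Bique, S.}
On constructions of fractal spaces using replacement and the combinatorial Loewner property.
arXiv:2406.08062.

\bibitem{AE3}
{\sc Anttila, R., and Eriksson-Bique, S.}
Cartesian products of Sierpi\'nski carpets do not attain their conformal dimension.
arXiv:2604.19600.

\bibitem{BB}
{\sc Barlow, M.~T., and Bass, R.~F.}
Brownian motion and harmonic analysis on Sierpinski carpets.
{\em Canad. J. Math. 51} (1999), 673--744.

\bibitem{BBKT}
{\sc Barlow, M.~T., Bass, R.~F., Kumagai, T., and Teplyaev, A.}
Uniqueness of Brownian motion on Sierpi\'nski carpets.
{\em J. Eur. Math. Soc. 12} (2010), 655--701.

\bibitem{Bj}
{\sc Bj\"orn, J.}
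Boundary continuity for quasiminimizers on metric spaces.
{\em Illinois J. Math. 46} (2002), 383--403.

\bibitem{BK}
{\sc Bonk, M., and Kleiner, B.}
Conformal dimension and Gromov hyperbolic groups with 2-sphere boundary.
{\em Geom. Topol. 9} (2005), 219--246.

\bibitem{BourK}
{\sc Bourdon, M., and Kleiner, B.}
Combinatorial modulus, the combinatorial Loewner property, and Coxeter groups.
{\em Groups Geom. Dyn. 7} (2013), 39--107.

\bibitem{Ch}
{\sc Cheeger, J.}
Differentiability of Lipschitz functions on metric measure spaces.
{\em Geom. Funct. Anal. 9} (1999), 428--517.

\bibitem{CEB}
{\sc Cheeger, J., and Eriksson-Bique, S.}
Thin Loewner carpets and their quasisymmetric embeddings in $S^2$.
{\em Comm. Pure Appl. Math. 76} (2023), 225--304.

\bibitem{DE}
{\sc David, G.~C., and Eriksson-Bique, S.}
Analytically one-dimensional planes and the Combinatorial Loewner Property.
arXiv:2408.17279.

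\bibitem{He}
{\sc Heinonen, J.}
{\em Lectures on analysis on metric spaces}.
Springer, New York, 2001.

\bibitem{HK}
{\sc Heinonen, J., and Koskela, P.}
Quasiconformal maps in metric spaces with controlled geometry.
{\em Acta Math. 181} (1998), 1--61.

\bibitem{HKST}
{\sc Heinonen, J., Koskela, P., Shanmugalingam, N., and Tyson, J.~T.}
Sobolev classes of Banach space-valued functions and quasiconformal mappings.
{\em J. Anal. Math. 85} (2001), 87--139.

\bibitem{HKSTbook}
{\sc Heinonen, J., Koskela, P., Shanmugalingam, N., and Tyson, J.~T.}
{\em Sobolev spaces on metric measure spaces}.
Cambridge University Press, 2015.

\bibitem{KM}
{\sc Kajino, N., and Murugan, M.}
On the conformal walk dimension: quasisymmetric uniformization for symmetric diffusions.
{\em Invent. Math. 231} (2023), 263--405.

\bibitem{KZ}
{\sc Keith, S., and Zhong, X.}
The Poincar\'e inequality is an open ended condition.
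{\em Ann. of Math. (2) 167} (2008), 575--599.

\bibitem{KS}
{\sc Kinnunen, J., and Shanmugalingam, N.}
Regularity of quasi-minimizers on metric spaces.
{\em Manuscripta Math. 105} (2001), 401--423.

\bibitem{Kl}
{\sc Kleiner, B.}
The asymptotic geometry of negatively curved spaces: uniformization, geometrization and rigidity.
In {\em International Congress of Mathematicians, Vol. II}. Eur. Math. Soc., Z\"urich, 2006, 743--768.

\bibitem{Kw}
{\sc Kwapisz, J.}
Conformal dimension via $p$-resistance: Sierpi\'nski carpet.
{\em Ann. Acad. Sci. Fenn. Math. 45} (2020), 3--51.

\bibitem{MT}
{\sc Mackay, J.~M., and Tyson, J.~T.}
{\em Conformal dimension: theory and application}.
Amer. Math. Soc., Providence, RI, 2010.

\bibitem{Mu}
{\sc Murugan, M.}
Poincar\'e inequalities on generalized Sierpi\'nski carpets.
arXiv:2612.16067.

\bibitem{MS}
{\sc Murugan, M., and Shimizu, R.}
First-order Sobolev spaces, self-similar energies and energy measures on the Sierpi\'nski carpet.
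{\em Comm. Pure Appl. Math.} (2025); arXiv:2308.06232.

\bibitem{Tu}
{\sc Tukia, P.}
On quasiconformal groups.
{\em J. Analyse Math. 46} (1986), 318--346.

\bibitem{Ty}
{\sc Tyson, J.~T.}
Quasiconformality and quasisymmetry in metric measure spaces.
{\em Ann. Acad. Sci. Fenn. Math. 23} (1998), 525--548.

\bibitem{Ya}
{\sc Yang, M.}
On the uniqueness of $p$-energy on the Sierpi\'nski carpet.
arXiv:2610.26720.

\end{thebibliography}

\end{document}
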